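# Logarithmic entanglement bounds for monitored free fermions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study free fermions whose occupation numbers are measured at a rate $\gamma>0$. For arbitrary local hopping and in every dimension, we prove that at large times each Rényi entropy of a cube of side $\ell$ is on average $O(\ell_0\ell^{d-1}\log(2+\ell/\ell_0))$, where $\ell_0$ is the mean free path. For weak continuous monitoring of the nearest neighbor model we prove the matching lower bound when $\ell_0\ll\ell\le\ell_0^{1+1/40}$, uniformly in large times. Both proofs use balance identities for the Hilbert–Schmidt norm of one-particle matrices.

**Keywords:** monitored fermions; entanglement entropy; counting statistics; energy balance.
**MSC:** 82C10; 81P15; 60H10.

## 1 Introduction

A quantum system under repeated observation follows a random trajectory. The Hamiltonian creates entanglement along the trajectory and the measurements remove it. The basic question is how the resulting entropy of a region grows with its size. The standard test case is a gas of free lattice fermions with monitored occupation numbers. Cao, Tilloy and De Luca [4] proposed a quasiparticle ansatz for this model, in which no entanglement is built beyond the mean free path $\ell_0$. The simulations of [1] showed logarithmic growth instead. Replica field theory [21, 20, 5] then led to the prediction that, at weak monitoring, a cube of side $\ell\gg\ell_0$ has entropy

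$$
\mathbb E S\approx \ell_0\,\ell^{d-1}\log(\ell/\ell_0). \tag{1.1}
$$

This is expected at all scales if $d\ge2$, and up to an exponentially large crossover length if $d=1$. See [18, 15] for recent work on other protocols and on disorder.

These derivations are not rigorous. The entropy is a nonlinear function of the state, and the equations for the moments of the state do not close. The closest rigorous result we know is due to Fidkowski, Haah and Hastings [9]. For $n$ modes mixed by random free-fermion unitaries, they show that a proxy for the second Rényi entropy is removed after $O(n^2)$ measurements, and they infer that a volume law cannot be sustained. Their setting has no geometry and gives no estimate at the order of the boundary.

In this article we prove that the right hand side of (1.1) is a universal upper bound. It holds in every dimension, at every measurement rate, for all Rényi entropies of positive index including the von Neumann entropy, and for disordered or time dependent Hamiltonians. We also prove (1.1) as a two-sided estimate on a range of scales that extends a power of $\ell_0$ beyond the mean free path. Hence the upper bound is optimal as an estimate uniform in $\gamma$, and the saturation suggested in [4] does not occur at the scale $\ell_0$.

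The main idea comes from the work of Komorowski, Olla and Simon on a harmonic chain with random velocity flips [12, Section 8]. They differentiate the squared Hilbert–Schmidt norm of the covariance matrix. The Hamiltonian part drops out, and the noise leaves a dissipation that controls the off-diagonal entries. Monitoring has the same effect on one-particle matrices of fermions. For the upper bound we apply this identity to an exponentially tilted evolution, and a localized version of it to the averaged covariance. For the lower bound we apply it to a controlled observable and to the linearized dynamics.

Two further ingredients connect these identities with entropy. The first is an operator inequality (Lemma 6.1) that bounds exponential moments of the particle number by a one-particle evolution. It is a fermionic analogue of Liggett's comparison inequality for exclusion [16, Chapter VIII]. The second is a determinant form of the Combes–Thomas argument [6] (Lemma 5.1). We also use several known ideas: the link between entropy and counting statistics [11], estimation of the charge from the measurement record [2], the duality between filtering and control [10], and Schatten quasi-norm estimates for fermionic entropies [14].

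We do not prove the lower bound in (1.1) as $\ell\to\infty$ at fixed $\gamma$, and we make no claim about a phase transition. Number conservation and locality are both used. Faster growth is predicted when either is dropped [8, 7].

Section 2 describes the model and Section 3 states the results. Section 4 formulates three intermediate propositions, from which the theorems are deduced in Section 5. The propositions are proved in Sections 6, 7 and 8. Two Fourier computations are left to the appendices.

## 2 Preliminaries

### 2.1 Monitored fermions on a graph

Let $\Lambda$ be a finite graph with graph distance $\operatorname{dist}$. On the fermionic Fock space over $\mathbb C^\Lambda$ we have the operators $c_x,c_x^*$ and $n_x=c_x^*c_x$. For matrices $F,X$ on $\mathbb C^\Lambda$ set

$$
d\Gamma(F)=\sum_{x,y}F_{xy}c_x^*c_y,\qquad \Gamma(X)=\bigoplus_k X^{\wedge k}.
$$

Then $\Gamma(XX')=\Gamma(X)\Gamma(X')$ and $\Gamma(e^F)=e^{d\Gamma(F)}$. The Hamiltonian is $H(t)=d\Gamma(h(t))$, where $h(t)$ is Hermitian, deterministic, piecewise continuous in $t$, and

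$$
h_{xy}(t)=0\ \text{ if }\operatorname{dist}(x,y)>1,\qquad \sum_{y\ne x}|h_{xy}(t)|\le J. \tag{2.1}
$$

The diagonal of $h$ is unrestricted. Random Hamiltonians that are independent of the measurement noise are covered by conditioning. The mean free path is

$$\ell_0:=1+J/\gamma .$$

Write $\langle\cdot\rangle_t$ for expectation in the state $\varrho_t$, and $\mathcal D_x\varrho=n_x\varrho n_x-\frac12\{n_x,\varrho\}$. We consider two schemes.

**(D)** *Diffusive monitoring* [4]. With independent Wiener processes $W_x$,

$$
d\varrho=\Big(-i[H,\varrho]+\gamma\sum_x\mathcal D_x\varrho\Big)dt+\sqrt\gamma\sum_x\big(\{n_x,\varrho\}-2\langle n_x\rangle\varrho\big)\,dW_x. \tag{2.2}
$$

**(P)** *Projective monitoring* [21]. Each site has an independent Poisson clock of rate $\gamma/2$. When it rings, $n_x$ is measured according to the Born rule. Between measurements the evolution is unitary.

A state is *Gaussian* with covariance $0\le G\le1$ if $\langle\Gamma(X)\rangle=\det(1-G+GX)$ for all $X$. In that case $\langle d\Gamma(F)\rangle=\operatorname{Tr}GF$, and the state is pure exactly when $G$ is a projection. An *occupation number state* is one for which $G$ is a diagonal projection. The initial state is always Gaussian. Both schemes preserve Gaussianity and purity [3, 4, 21]. Under (D) the covariance solves

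$$
dG=\big(-i[h,G]-\gamma G^{\rm o}\big)dt+\sqrt\gamma\sum_zD_z\,dW_z,\qquad D_z=P_zG+GP_z-2GP_zG, \tag{2.3}
$$

where $P_z$ projects onto the basis vector $e_z$, and $G^{\rm o}$ is the off-diagonal part of $G$.

Let $G_A$ be the restriction of $G$ to $A\subset\Lambda$. The Rényi entropy of $A$ is [19]

$$
S_\alpha(A,t)=\frac1{1-\alpha}\operatorname{Tr}\log\big(G_A(t)^\alpha+(1-G_A(t))^\alpha\big),
$$

extended by continuity to $\alpha=1$ (the von Neumann entropy) and $\alpha=\infty$. It is nonincreasing in $\alpha$.

### 2.2 Notations

- $X^{\rm d}$ and $X^{\rm o}$ are the diagonal and off-diagonal parts of $X$. Functions on $\Lambda$ are identified with diagonal matrices.
- $\|X\|$, $\|X\|_1$ and $\|X\|_\infty$ are the Hilbert–Schmidt, trace and operator norms. The singular values of $X$ are $\mu_i(X)$.
- For $Q\subset\Lambda$, we let $Q_r=\{x:\operatorname{dist}(x,Q)<r\}$.
- For Hermitian $F$, we put
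$$
\mathcal K(G,F)=\tfrac12\big(GF(1-G)+(1-G)FG\big),\qquad \operatorname{Cov}_G(F,F')=\operatorname{Tr}\big(\mathcal K(G,F)F'\big).
$$
By Wick's rule this is the symmetrized covariance of $d\Gamma(F)$ and $d\Gamma(F')$. We write $\operatorname{Var}_t(F)=\operatorname{Cov}_{G_t}(F,F)$. Diagonalizing $G$ gives
$$
\|\mathcal K(G,F)\|\le\tfrac12\|F\|,\qquad 0\le\operatorname{Cov}_G(F,F)\le\tfrac12\|F\|^2. \tag{2.4}
$$
- $a\lesssim b$ means $a\le Cb$, and $a\approx b$ means $a\lesssim b\lesssim a$. In the proof of the upper bound, constants depend at most on $\alpha$. In the proof of the lower bound, they depend only on $d$ and the density $\nu$.

## 3 Entanglement bounds: statements of the main results

### 3.1 The upper bound

For $x\in A$ let $\delta(x)=\operatorname{dist}(x,\Lambda\setminus A)\in[1,\infty]$.

**Theorem 3.1 (Upper bound).** *For each $\alpha>0$ there is a constant $C_\alpha$ with the following property. For every finite graph, every $h$ satisfying (2.1), every $\gamma>0$, both schemes, every Gaussian initial state, and all $A\subset\Lambda$ and $t>0$,*

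$$
\mathbb E S_\alpha(A,t)\le C_\alpha\sum_{x\in A}\min\Big\{1,\ \frac{\ell_0}{\delta(x)}+\frac1{\gamma t}\Big\}. \tag{3.1}
$$

*If the initial state is an occupation number state, then also*

$$
\mathbb E S_\alpha(A,t)\le C_\alpha\sum_{x\in A}\min\Big\{1,\ \frac{\ell_0}{\delta(x)},\ \frac{\ell_0^2(1+\gamma t)}{\delta(x)^2}\Big\}. \tag{3.2}
$$

Taking $A=\Lambda$ gives the purification bound $\mathbb ES_\alpha(\Lambda,t)\le C_\alpha|\Lambda|/(\gamma t)$. This is the rate found in [9], now for all $\alpha>0$ and all Hamiltonians.

If $A$ is a cube of side $\ell<L$ in $(\mathbb Z/L\mathbb Z)^d$, each value of $\delta$ is taken by at most $2d\ell^{d-1}$ sites, and $\delta\le\ell$. Summing over these values gives the following.

**Corollary 3.2.** *For such a cube,*

$$
\mathbb ES_\alpha(A,t)\le C_{\alpha,d}\Big(\ell_0\ell^{d-1}\log(2+\ell/\ell_0)+\frac{\ell^d}{\gamma t}\Big).
$$

*Starting from an occupation number state, for all $t>0$,*

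$$
\mathbb ES_\alpha(A,t)\le C_{\alpha,d}\,\ell_0\ell^{d-1}\log\big(2+\min\{\ell/\ell_0,\gamma t\}\big).
$$

### 3.2 The lower bound

**Assumption 3.3.** The graph is $(\mathbb Z/L\mathbb Z)^d$ with $L$ even, and $V=L^d$. The matrix $h$ is $J/(2d)$ times the adjacency matrix, and the scheme is (D). The initial covariance is a projection, invariant under translations by $2\mathbb Z^d$, with density $\nu=V^{-1}\operatorname{Tr}G_0\in(0,1)$.

Fermi seas and the checkerboard (Néel) state satisfy this assumption.

**Theorem 3.4 (Lower bound).** *Under Assumption 3.3 there are $c,T_0>0$, depending only on $d$ and $\nu$, with the following property. If $A$ is a cube of side $\ell\le L/2$ and*

$$
T:=\min\{\ell/\ell_0,\ \gamma t,\ \ell_0^{1/40}\}\ge T_0,
$$

*then for every $\alpha\in(0,\infty]$,*

$$
\mathbb ES_\alpha(A,t)\ge c\,\ell_0\ell^{d-1}\log T .
$$

There is no upper restriction on $t$ or $L$. For the Néel state, Corollary 3.2 and Theorem 3.4 give

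$$
\mathbb ES_\alpha(A,t)\approx\ell_0\ell^{d-1}\log\min\{\ell/\ell_0,\gamma t\}
$$

whenever this minimum lies in $[T_0,\ell_0^{1/40}]$, with constants depending on $\alpha$ and $d$. Thus the logarithmic growth in space, the logarithmic growth in time and the prefactor $\ell_0$ are all attained.

## 4 Sketches of proof and intermediate results

From now on we rescale time so that $\gamma=1$ and $\ell_0=1+J$.

### 4.1 Counting statistics

For a real function $f$ define

$$
\Psi_t(f)=\log\langle e^{d\Gamma(f)}\rangle_t+\log\langle e^{-d\Gamma(f)}\rangle_t .
$$

The upper bound is reduced to an estimate of $\Psi_t$ at a single length scale.

**Proposition 4.1.** *Let $Q\subset\Lambda$, $r\ge1$, and $\chi(x)=(1-\operatorname{dist}(x,Q)/r)_+$. Suppose that $\lambda,\tau>0$ satisfy*

$$
\lambda\le r,\qquad J\tau\le r,\qquad J^2\lambda^2\tau\le r^2. \tag{4.1}
$$

*(a) If $4\lambda\le\tau\le t$, then $\mathbb E\Psi_t(\lambda\chi)\lesssim\lambda^2|Q_{3r}|/\tau$.*

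*(b) If $\tau=t$ and the initial state is an occupation number state, then $\mathbb E\Psi_t(\lambda\chi)\lesssim\lambda^2|Q_{3r}|J^2t/r^2$.*

This is proved in Section 6. Since the bound is polynomial in $\lambda$, it also controls the very small eigenvalues of $G_A(1-G_A)$. That is what gives access to the indices $\alpha\le1$.

### 4.2 Structure factor and self-averaging

In this subsection Assumption 3.3 is in force and $L\ge J$. For $q\in\frac{2\pi}L\mathbb Z^d\cap(-\pi,\pi]^d$ define $k(q)\ge0$ by

$$
k(q)^2=(J/d)^2\sum_i(1-\cos q_i),\qquad\text{so that}\quad k(q)\approx J|q|.
$$

**Proposition 4.2.** *If $J$ is sufficiently large, $T\le\min\{t,\ell_0^{1/40}\}$ and $1/T\le k(q)\le1$, then*

$$
\mathbb E\operatorname{Var}_t(\cos(q\cdot x))\gtrsim k(q)V .
$$

The proof, in Section 7, uses an exact balance for the variance. In this balance the loss due to measurement is the square of a random quantity, and we need to replace that quantity by its mean. The next result, proved in Section 8, justifies the replacement. Put $\eta=J^{-1/8}$.

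**Proposition 4.3 (Self-averaging).** *There is $c_0>0$ such that the following holds if $1\le\tau\le t$ and $\eta\tau^2\le c_0$. Let $I=[t-\tau,t]$, and let $\mathbb E'$ be the conditional expectation given the trajectory up to time $t-\tau$.*

*(a) We have $\displaystyle\int_I\mathbb E\|G_s^{\rm d}-\nu\|^2ds\lesssim\eta\tau V$.*

*(b) Let $(F_s)_{s\in I}$ be a $C^1$ family of Hermitian matrices, determined by the trajectory up to time $t-\tau$, with*
$$\|F_s\|\le\sqrt V,\qquad \|\partial_sF_s+i[h,F_s]\|\le3\sqrt V.$$
*Then $\mathcal K_s=\mathcal K(G_s,F_s)$ satisfies*

$$
\int_I\mathbb E'\|\mathcal K_s^{\rm d}-\mathbb E'\mathcal K_s^{\rm d}\|^2ds\lesssim\eta\tau^3V .
$$

The two theorems are proved independently. Proposition 4.1 implies Theorem 3.1. Proposition 4.3 implies Proposition 4.2, which implies Theorem 3.4.

## 5 Proofs of the entanglement theorems

### 5.1 Proof of Theorem 3.1

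By monotonicity we may assume $\alpha\le1/2$. Write $G=G_t$, and consider the orthogonal projection

$$
\mathsf P=\begin{pmatrix}G&\sqrt{G(1-G)}\\ \sqrt{G(1-G)}&1-G\end{pmatrix}
$$

on $\mathbb C^\Lambda\oplus\mathbb C^\Lambda$. Functions on $\Lambda$ are extended by zero to the second summand. For $Q\subset A$ set

$$
\mathsf T_Q=1_Q\mathsf P(1-1_A),\qquad \mathcal S(Q)=\sum_i\mu_i(\mathsf T_Q)^{2\alpha}.
$$

Clearly $\mathcal S(Q)\le|Q|$, and $\mathsf T_A\mathsf T_A^*=G_A(1-G_A)$. For $p\in[0,1]$ we have

$$\frac1{1-\alpha}\log(p^\alpha+(1-p)^\alpha)\le3\,(p(1-p))^\alpha,$$

so $S_\alpha(A,t)\le3\mathcal S(A)$. The Rotfel'd–McCarthy inequality [22, 17] states that $X\mapsto\sum_i\mu_i(X)^\beta$ is subadditive for $0<\beta\le1$. Therefore, for any partition $A=\bigcup_jQ^j$,

$$
S_\alpha(A,t)\le3\sum_j\mathcal S(Q^j). \tag{5.1}
$$

**Lemma 5.1.** *If $f=\lambda$ on $Q$ and $f=0$ outside $A$, then*

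$$
\sum_i\log_+\big(e^\lambda\mu_i(\mathsf T_Q)^2\big)\le\Psi_t(f).
$$

*Proof.* Write $\mathsf P=\mathsf V\mathsf V^*$ with $\mathsf V$ an isometry, and put $\mathsf M_\pm=\mathsf V^*e^{\pm f}\mathsf V$. Then

$$\langle e^{\pm d\Gamma(f)}\rangle_t=\det(1+(e^{\pm f}-1)\mathsf P)=\det\mathsf M_\pm.$$

The squares of the nonzero singular values of $\mathsf P_f=e^{f/2}\mathsf Pe^{-f/2}$ are the eigenvalues of $\mathsf M_+\mathsf M_-$. They are at least $1$, because $\mathsf P_f$ is idempotent. Hence $\Psi_t(f)=\sum_i\log_+\mu_i(\mathsf P_f)^2$. Finally $1_Q\mathsf P_f(1-1_A)=e^{\lambda/2}\mathsf T_Q$, so $e^{\lambda/2}\mu_i(\mathsf T_Q)\le\mu_i(\mathsf P_f)$. ∎

**One layer.** Let $\psi(r)$ be the summand in (3.1), or in (3.2) for an occupation number state, with $\delta(x)$ replaced by $r$. We claim that

$$
\mathbb E\mathcal S(Q)\lesssim|Q_{3r}|\,\psi(r)\qquad\text{if } r\ge1\text{ and }Q_{3r}\subset A. \tag{5.2}
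$$

Let $N(\lambda)=\#\{i:\mu_i(\mathsf T_Q)^2>e^{-\lambda}\}$. This function is nondecreasing, and

$$
\mathcal S(Q)=\alpha\int_0^\infty e^{-\alpha\lambda}N(\lambda)\,d\lambda,\qquad N(\lambda)\le\min\{|Q|,\ \Psi_t(2\lambda\chi)/\lambda\},
$$

where we used Lemma 5.1. It is therefore enough to prove $\mathbb EN(\lambda)\lesssim\lambda^2|Q_{3r}|\psi(r)$ for $\lambda\ge1$.

Take $\tau=\min\{t,r/\ell_0\}$. If $\tau\ge8\lambda^2$, the hypotheses of Proposition 4.1(a) hold with $2\lambda$ in place of $\lambda$. If $\tau<8\lambda^2$, we use $N\le|Q|$. In both cases

$$\mathbb EN(\lambda)\lesssim\lambda^2|Q_{3r}|/\tau .$$

Together with $N\le|Q|$, this proves the claim for (3.1), and for (3.2) when $t\ge r/\ell_0$.

Now let $t<r/\ell_0$, with an occupation number state at time zero. If $4\lambda^2(1+J^2t)\le r^2$ we apply Proposition 4.1(b), and otherwise we use $N\le|Q|$. This gives

$$\mathbb EN(\lambda)\lesssim\lambda^2|Q_{3r}|\,(1+J^2t)/r^2.$$

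The last factor is at most $\min\{2\ell_0/r,\ \ell_0^2(1+t)/r^2\}$, and (5.2) follows.

**Summation of the layers.** Partition $A$ into the sets $\{\delta<8\}$, $\{\delta=\infty\}$ and

$$Q^j=\{2^j\le\delta<2^{j+1}\},\qquad j\ge3.$$

On the first set $\psi(\delta)\ge1/64$, so the bound $\mathcal S(Q)\le|Q|$ suffices. The second set is a union of connected components, and there we let $r\to\infty$ in (5.2).

For $Q^j$ take $r=2^j/6$. On $Q^j_{3r}$ we have $3r<\delta<15r$. Thus $Q^j_{3r}\subset A$, and $\psi(r)\lesssim\psi(\delta(x))$ on this set. Each site belongs to at most three of the sets $Q^j_{3r}$. The theorem follows from (5.1) and (5.2). ∎

### 5.2 Proof of Theorem 3.4

A large $T_0$ forces $J$ to be large, and $L\ge\ell\ge JT$. Since $-\log\max\{p,1-p\}\ge p(1-p)$,

$$
S_\alpha(A,t)\ge S_\infty(A,t)\ge\operatorname{Tr}G_A(1-G_A)=\operatorname{Var}_t(1_A).
$$

Let $\hat1_A(q)=\sum_{x\in A}e^{-iq\cdot x}$. Averaging over translations diagonalizes the quadratic form:

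$$
\frac1V\sum_z\operatorname{Var}_t(1_{A+z})=\frac1{V^2}\sum_q|\hat1_A(q)|^2\big(\operatorname{Var}_t(\cos(q\cdot x))+\operatorname{Var}_t(\sin(q\cdot x))\big).
$$

By Proposition 4.2, the expectation of this expression is at least a constant times

$$
\frac1V\sum_{q:\ 1/T\le k(q)\le1}|\hat1_A(q)|^2k(q)\ \gtrsim\ J\ell^{d-1}\log T. \tag{5.3}
$$

The estimate (5.3) is proved in Appendix B.

By periodicity, $\mathbb E\operatorname{Var}_t(1_{A+z})$ depends only on $z$ modulo $2$. For $z\in\{0,1\}^d$, (2.4) gives

$$\operatorname{Var}_t(1_{A+z})\le2\operatorname{Var}_t(1_A)+2d\ell^{d-1}.$$

Hence $\mathbb E\operatorname{Var}_t(1_A)\ge c'J\ell^{d-1}\log T-d\ell^{d-1}$ for some $c'>0$. The last term is absorbed when $T_0$ is large. ∎

## 6 The tilted dynamics and its energy balance

This section proves Proposition 4.1. In case (a) we condition on the state at time $t-\tau$. Thus in both cases we may work on $[0,\tau]$ with a deterministic initial covariance $G_0$. We write $f=\lambda\chi$ and $v=|Q_{3r}|$.

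### 6.1 A comparison inequality

Let $\Gamma'(X)[Y]=\frac d{d\varepsilon}\Gamma(X+\varepsilon Y)\big|_{\varepsilon=0}$. By multiplicativity,

$$
i[H,\Gamma(X)]=\Gamma'(X)\big[i[h,X]\big],\qquad\{n_x,\Gamma(X)\}=\Gamma'(X)\big[\{P_x,X\}\big]. \tag{6.1}
$$

For the remaining part of the generator we have an inequality.

**Lemma 6.1.** *If $X>0$, then $n_x\Gamma(X)n_x\le\Gamma'(X)[P_xXP_x]$.*

*Proof.* Let $Y=X^{1/2}$, $\xi=Y^{-1}e_x$ and $\zeta=Ye_x$. Write $c^*(\xi)=\sum_y\xi_yc_y^*$, and let $c(\xi)$ be its adjoint. Then

$$n_x\Gamma(Y)=\Gamma(Y)\,d\Gamma(Y^{-1}P_xY)=\Gamma(Y)c^*(\xi)c(\zeta).$$

The anticommutation relations give $c(\zeta)c^*(\zeta)\le|\zeta|^2=X_{xx}$. Therefore

$$
n_x\Gamma(X)n_x\le X_{xx}\,\Gamma(Y)c^*(\xi)c(\xi)\Gamma(Y)=\Gamma(Y)\,d\Gamma\big(Y^{-1}P_xXP_xY^{-1}\big)\,\Gamma(Y).
$$

The right hand side equals $\Gamma'(X)[P_xXP_x]$. ∎

### 6.2 Tilting by the measurement record

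Let $a$ be a real function with $\|a\|_\infty\le1/4$. We define a positive process $M^a$ and a parameter $\theta$ for each scheme.

- Under (D), let $\theta=0$, let $Y_x(s)=W_x(s)+2\int_0^s\langle n_x\rangle\,ds'$, and put
$$M^a_s=\exp\Big(\tfrac12\sum_xa_xY_x(s)-\tfrac s8\|a\|^2\Big).$$
- Under (P), let $\theta=1$, let $Y_x(s)$ count the outcomes $n_x=1$ up to time $s$, and put
$$M^a_s=\prod_x(1+2a_x)^{Y_x(s)}.$$

In the first case $M^a_\tau M^{-a}_\tau=e^{-\tau\|a\|^2/4}$. In the second case $M^a_\tau M^{-a}_\tau=\prod_x(1-4a_x^2)^{Y_x(\tau)}$ and $\mathbb EY_x(\tau)\le\tau/2$. In both cases,

$$
-\mathbb E\log(M^a_\tau M^{-a}_\tau)\le4\tau\|a\|^2. \tag{6.2}
$$

By Itô's formula, or its version for jumps, every operator $\mathcal X$ satisfies $\frac d{ds}\mathbb E[M^a_s\langle\mathcal X\rangle_s]=\mathbb E[M^a_s\langle\mathcal L^a\mathcal X\rangle_s]$, where

$$
\mathcal L^a\mathcal X=i[H,\mathcal X]+\sum_x(1+\theta a_x)\,n_x\mathcal Xn_x-\frac12\sum_x\big(1-(1-\theta)a_x\big)\{n_x,\mathcal X\}.
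$$

Let $X_s$ solve the corresponding backward one-particle equation

$$
-\partial_sX=i[h,X]-X^{\rm o}+\theta aX^{\rm d}+\tfrac{1-\theta}2\{a,X\},\qquad X_\tau>0. \tag{6.3}
$$

The right hand side is the sum of a generator of congruences and the positivity preserving map $X\mapsto(1+\theta a)X^{\rm d}$. Hence $X_s>0$. By (6.1) and Lemma 6.1, $\partial_s\Gamma(X_s)+\mathcal L^a\Gamma(X_s)\le0$. Consequently

$$
\mathbb E\big[M^a_\tau\langle\Gamma(X_\tau)\rangle_\tau\big]\le\det(1-G_0+G_0X_0). \tag{6.4}
$$

Set $u=f/\tau$ in case (a) and $u=0$ in case (b), and let $\phi_s=f-(\tau-s)u$. Denote by $X^\pm$ the solution of (6.3) with $a=\mp u$ and $X^\pm_\tau=e^{\pm f}$. Define Hermitian matrices $R^\pm$ by

$$
X_s^\pm=e^{\pm\phi_s/2}(1+R_s^\pm)e^{\pm\phi_s/2}.
$$

In case (a), $\phi_0=0$. In case (b), $G_0$ is a projection commuting with $\phi_0$. In either case the determinant in (6.4) equals

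$$e^{\pm\operatorname{Tr}G_0\phi_0}\det(1+G_0R_0^\pm).$$

Moreover $\log\det(1+G_0R_0^\pm)\le\operatorname{Tr}G_0R_0^\pm$, since the eigenvalues of $1+G_0R_0^\pm$ are positive. We apply Jensen's inequality to (6.4) for each sign and add the results. By (6.2),

$$
\mathbb E\Psi_\tau(f)\le\operatorname{Tr}G_0(R_0^++R_0^-)+4\tau\|u\|^2. \tag{6.5}
$$

### 6.3 Energy balance

Define the Hermitian matrices

$$
\tilde h_{xy}=h_{xy}\cosh\tfrac{\phi_y-\phi_x}2,\qquad B_{xy}=ih_{xy}\sinh\tfrac{\phi_y-\phi_x}2 .
$$

Substitution in (6.3) gives $R^\pm_\tau=0$ and

$$
-\partial_sR^\pm=i[\tilde h,R^\pm]-(R^\pm)^{\rm o}\pm2B\pm\{B,R^\pm\}\pm\tfrac\theta2\{u,(R^\pm)^{\rm o}\}. \tag{6.6}
$$

Across an edge $|\phi_x-\phi_y|\le\lambda/r\le1$. With $b=J\lambda/r$ we therefore have

$$
\sum_y|B_{xy}|\le b,\qquad \sum_{y\ne x}|\tilde h_{xy}|\le2J.
$$

The matrix $B$ has zero diagonal, and its rows vanish outside $Q_{2r}$. In particular $\|B\|_\infty\le b$ and $\|B\|^2\le b^2v$. By (4.1), $b^2\tau\le1$.

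**Lemma 6.2 (Energy balance).** *We have*

$$
\sup_{s\le\tau}\|R_s^\pm\|^2+\int_0^\tau\|(R_s^\pm)^{\rm o}\|^2ds\lesssim b^2\tau v .
$$

*Proof.* Write $R=R^\pm$. The commutator does not change the Hilbert–Schmidt norm, so

$$
-\tfrac12\partial_s\|R\|^2+\|R^{\rm o}\|^2=\pm\Big(2\operatorname{Tr}BR+2\operatorname{Tr}BR^2+\theta\operatorname{Tr}u(R^{\rm o})^2\Big). \tag{6.7}
$$

Because $B^{\rm d}=0$, each term on the right contains a factor $R^{\rm o}$:

$$
|\operatorname{Tr}BR|\le\|B\|\|R^{\rm o}\|,\qquad|\operatorname{Tr}BR^2|=|\operatorname{Tr}B(R^{\rm o}R+R^{\rm d}R^{\rm o})|\le2b\|R\|\|R^{\rm o}\|.
$$

Also $\|u\|_\infty\le1/4$. Young's inequality now gives

$$
-\tfrac12\partial_s\|R\|^2+\tfrac14\|R^{\rm o}\|^2\le4b^2v+16b^2\|R\|^2.
$$

We conclude by Gronwall's inequality, since $b^2\tau\le1$. ∎

Next let $\bar G$ solve

$$\partial_s\bar G=-i[\tilde h,\bar G]-\bar G^{\rm o},\qquad \bar G_0=G_0.$$

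This evolution preserves positivity and the identity, so $0\le\bar G\le1$.

**Lemma 6.3 (Local energy balance).** *We have*

$$
\int_0^\tau\sum_{x\in Q_{2r}}|\bar G_s^{\rm o}e_x|^2ds\le3v .
$$

*Proof.* Let $\omega(x)=\min\{1,(3-\operatorname{dist}(x,Q)/r)_+\}$. Then

$$
\partial_s\operatorname{Tr}\omega\bar G^2+2\sum_x\omega(x)|\bar G^{\rm o}e_x|^2=-i\operatorname{Tr}[\omega,\tilde h]\bar G^2 .
$$

The entries of $\bar G^2$ have modulus at most $1$, so the right hand side is at most $4Jv/r$. Integrate in time, and use $0\le\operatorname{Tr}\omega\bar G^2\le v$ and $J\tau\le r$. ∎

### 6.4 Proof of Proposition 4.1

Add the two equations (6.6) and pair the sum with $\bar G$. The sources $\pm2B$ cancel. With $\Delta=R^+-R^-$ we obtain

$$
\operatorname{Tr}G_0(R_0^++R_0^-)=\int_0^\tau\operatorname{Tr}\bar G\Big(\{B,\Delta^{\rm o}\}+\tfrac\theta2\{u,\Delta^{\rm o}\}+\{B,\Delta^{\rm d}\}\Big)ds .
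$$

The first two terms of the integrand are together at most $(2\|B\|+\|u\|)\|\Delta^{\rm o}\|$. The third involves only off-diagonal entries of $\bar G$, and is at most

$$
2b\|\Delta\|\Big(\sum_{x\in Q_{2r}}|\bar G^{\rm o}e_x|^2\Big)^{1/2}.
$$

Lemmas 6.2 and 6.3, the Cauchy–Schwarz inequality and (6.5) yield

$$
\mathbb E\Psi_\tau(f)\lesssim b^2\tau v+\tau\|u\|^2 .
$$

In case (b) this is the assertion. In case (a) both terms are at most $\lambda^2v/\tau$, since $J\tau\le r$. ∎

## 7 Variance balance and the structure factor

In this section and the next, Assumption 3.3 holds. In particular $G_s$ is a projection.

### 7.1 The balance identity

**Lemma 7.1.** *Let $F_s$ be Hermitian, deterministic and $C^1$, and let $\mathcal K_s=\mathcal K(G_s,F_s)$. Then*

$$
\frac d{ds}\mathbb E\operatorname{Var}_s(F_s)=2\mathbb E\operatorname{Cov}_{G_s}\big(F,\ \partial_sF+i[h,F]-F^{\rm o}\big)+\mathbb E\mathcal N_s-4\mathbb E\|\mathcal K_s^{\rm d}\|^2, \tag{7.1}
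$$

*where, with $m_x=\min\{G_{xx},1-G_{xx}\}$,*

$$
\sum_xm_x|F^{\rm o}e_x|^2\le\mathcal N_s\le\|F^{\rm o}\|^2. \tag{7.2}
$$

*Proof.* Let $O=d\Gamma(F)$, and apply Itô's formula to $\langle O^2\rangle-\langle O\rangle^2$. The martingale part of $d\langle O\rangle$ is $2\sum_z(\mathcal K_s)_{zz}dW_z$. Furthermore,

$$\mathcal D_x(O^2)=\{O,\mathcal D_xO\}+(i[n_x,O])^2.$$

This gives (7.1) with $\mathcal N_s=\sum_x\langle(i[n_x,O])^2\rangle_s$.

Let $\zeta=F^{\rm o}e_x$, which is orthogonal to $e_x$. If $\zeta\ne0$, let $n_\zeta$ be the occupation number of the mode $\zeta/|\zeta|$. Then

$$(i[n_x,O])^2=|\zeta|^2(n_x+n_\zeta-2n_xn_\zeta).$$

The operator in parentheses is a projection. By Wick's rule $\langle n_xn_\zeta\rangle\le\langle n_x\rangle\langle n_\zeta\rangle$, so its expectation is at least $m_x$. ∎

### 7.2 Proof of Proposition 4.2

Write $k=k(q)$, $\tau=1/k$ and $f(x)=\cos(q\cdot x)$. Since $q$ is small and nonzero, $\|f\|^2=V/2$. We have $1\le\tau\le T\le t$, and

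$$
\eta\tau^4\lesssim J^{-1/40}. \tag{7.3}
$$

So Proposition 4.3 applies when $J$ is large. We use its notation.

**Step 1: a controlled observable.** Let $F_s$, $s\in I$, solve the linear equation

$$
\partial_sF+i[h,F]-F^{\rm o}=u_s:=4\mathbb E'\mathcal K(G_s,F_s)^{\rm d},\qquad F_t=f. \tag{7.4}
$$

It is deterministic under $\mathbb E'$. By (2.4),

$$
\operatorname{Tr}uF=4\mathbb E'\operatorname{Cov}_G(F,F^{\rm d})\ge-\mathbb E'\operatorname{Cov}_G(F^{\rm o},F^{\rm o})\ge-\tfrac12\|F^{\rm o}\|^2.
$$

The energy balance for (7.4) therefore reads

$$\tfrac12\partial_s\|F\|^2=\|F^{\rm o}\|^2+\operatorname{Tr}uF\ge0.$$

Thus $\|F_s\|\le\sqrt V$ and $\|u_s\|\le2\sqrt V$, and $F$ satisfies the hypotheses of Proposition 4.3(b).

In (7.1), applied under $\mathbb E'$, the first term on the right equals $\frac12\|u\|^2$. The last term equals

$$-\tfrac14\|u\|^2-4\mathbb E'\|\mathcal K^{\rm d}-\mathbb E'\mathcal K^{\rm d}\|^2.$$

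Integrating over $I$ and dropping the initial variance, we obtain

$$
\mathbb E'\operatorname{Var}_t(f)\ge\int_I\Big(\mathbb E'\mathcal N_s+\tfrac14\|u_s\|^2\Big)ds-C\eta\tau^3V. \tag{7.5}
$$

**Step 2: sites of extreme density.** Let $\nu_*=\min\{\nu,1-\nu\}$ and

$$\mathcal B_s=\{x:\mathbb E'm_x(s)<\nu_*/2\}.$$

Since $m_x\ge\nu_*-|G_{xx}-\nu|$, Proposition 4.3(a) gives $\mathbb E\int_I|\mathcal B_s|\,ds\lesssim\eta\tau V$. Define

$$
y_s^2=\frac1V\Big(\sum_{x\notin\mathcal B_s}|F_s^{\rm o}e_x|^2+|\mathcal B_s|\Big),\qquad\Theta=\int_I\Big(y_s^2+\frac{\|u_s\|^2}V\Big)ds .
$$

By (7.2) and (7.5),

$$
\mathbb E\operatorname{Var}_t(f)\ge\tfrac12\nu_*V\,\mathbb E\Theta-C\eta\tau^3V. \tag{7.6}
$$

For any matrix $Z$ with zero diagonal, splitting the sum over $x$ according to $\mathcal B_s$ gives

$$
|\operatorname{Tr}ZF_s|\le\|Z\|_\infty\sum_x|F_s^{\rm o}e_x|\le2\|Z\|_\infty Vy_s. \tag{7.7}
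$$

**Step 3: the cost of the control.** We show that $\Theta\gtrsim k$ on every trajectory. Put $\mathsf j=i[h,f]$ and $\mathsf m=[h,[h,f]]$. Then

$$
\mathsf j^{\rm d}=0,\qquad\mathsf m^{\rm d}=k^2f,\qquad\|\mathsf j\|_\infty\lesssim k,\qquad\|\mathsf m^{\rm o}\|_\infty\lesssim k^2 .
$$

The second identity follows from $\mathsf m_{xx}=2\sum_y|h_{xy}|^2(f_x-f_y)$. For the bounds, note that each commutation of $e^{\pm iq\cdot x}$ with $h$ produces a Fourier multiplier of size $O(J|q|)$.

Let $\xi(s)=V^{-1}\operatorname{Tr}fF_s$ and $\zeta(s)=V^{-1}\operatorname{Tr}\mathsf jF_s$. From (7.4),

$$
\xi'=\zeta+V^{-1}\operatorname{Tr}fu,\qquad k^2\xi=\zeta-\zeta'-V^{-1}\operatorname{Tr}\mathsf m^{\rm o}F,\qquad\xi(t)=\tfrac12 .
$$

By (7.7), $|\zeta|\lesssim ky$. The first equation then gives $|\xi-\frac12|\lesssim(\tau\Theta)^{1/2}$ on $I$. Multiply the second equation by $\sin(\pi k(t-s))$, which vanishes at both ends of $I$, and integrate by parts. Using (7.7) and $k\le1$, we get

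$$
\frac{2k}\pi\Big(\frac12-C(\tau\Theta)^{1/2}\Big)\le Ck\int_Iy_s\,ds\le Ck(\tau\Theta)^{1/2}.
$$

Hence $\tau\Theta\gtrsim1$. Inserting this in (7.6) and using (7.3) completes the proof. ∎

## 8 Self-averaging

This section proves Proposition 4.3. If $c_0$ is small, then $J$ is large. Fix $\sigma_0=J^{-1/2}$ and an even integer $w\in[J^{1/4},2J^{1/4}]$. Let $\pi_x$ be $w^{-d}$ times the indicator of $x+[0,w)^d$, and define the local average $(\Pi g)(x)=\operatorname{Tr}\pi_xg$ of a function $g$. Note that

$$\sum_x\pi_x^2=w^{-d}\le\eta.$$

We write $\mathcal U_\sigma K=e^{-i\sigma h}Ke^{i\sigma h}$ for the free evolution, and $\Xi=1-2G$, which is a Hermitian unitary matrix.

### 8.1 High frequencies

The free evolution removes the rapidly varying part of the diagonal. In Appendix A we show that every matrix $K$ satisfies

$$
\int_0^{\sigma_0}\|(1-\Pi)(\mathcal U_\sigma K)^{\rm d}\|^2d\sigma\lesssim\eta\,\sigma_0\|K\|^2. \tag{8.1}
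$$

**Lemma 8.1.** *Let $K_s$ be a matrix valued process on an interval of length $\tau\ge1$. Suppose that*

$$
\mathbb E\|K_s\|^2\le\mathfrak m,\qquad\mathbb E\|K_{s+\sigma}-\mathcal U_\sigma K_s\|^2\lesssim\sigma\mathfrak m\quad(0\le\sigma\le1).
$$

*Then $\int\mathbb E\|(1-\Pi)K_s^{\rm d}\|^2ds\lesssim\eta\tau\mathfrak m$.*

*Proof.* Cut the interval into at most $2\tau/\sigma_0$ pieces of length at most $\sigma_0$. On each piece, compare $K$ with the free evolution from the left endpoint. Then use (8.1) and $\sigma_0\le\eta$. ∎

We also need the corresponding increment of $G$. Since $D_z=\frac12(P_z-\Xi P_z\Xi)$, we have $\sum_zD_z^2\le1$. Moreover $\|G^{\rm o}\|_\infty\le1$. Duhamel's formula for (2.3) and the Itô isometry give the operator inequality

$$
\mathbb E\big[(G_{s+\sigma}-\mathcal U_\sigma G_s)^2\,\big|\,G_s\big]\le4\sigma,\qquad0\le\sigma\le1. \tag{8.2}
$$

### 8.2 Energy balance for the linearized dynamics

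Equation (2.3) has smooth coefficients on the compact manifold of projections of a given rank. It therefore generates a smooth stochastic flow [13]. A tangent vector at $G$ is a Hermitian matrix $K$ with $\Xi K+K\Xi=0$. The derivative of the flow transports it according to

$$
dK=\big(-i[h,K]-K^{\rm o}\big)ds+\sum_z(\Xi P_zK+KP_z\Xi)\,dW_z. \tag{8.3}
$$

**Lemma 8.2.** *For any initial projection and any tangent vector $K_0$ at it,*

$$\sup_{s\le\tau}\mathbb E\|K_s\|^2\le10\tau\|K_0\|^2.$$

*Proof.* We have

$$\|\Xi P_zK+KP_z\Xi\|^2=2|Ke_z|^2+2\operatorname{Re}\big((K\Xi)_{zz}^2\big).$$

The last term is nonpositive, since $K\Xi$ is anti-Hermitian. Itô's formula gives

$$
\frac d{ds}\mathbb E\|K\|^2\le-2\mathbb E\|K^{\rm o}\|^2+2\mathbb E\|K\|^2=2\mathbb E\|K^{\rm d}\|^2. \tag{8.4}
$$

In particular $\mathfrak m=\sup_{s\le\tau}\mathbb E\|K_s\|^2$ is finite. By (8.3) and Duhamel's formula, Lemma 8.1 applies to $K$.

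For the low frequencies, apply Duhamel's formula with the semigroup generated by the drift in (8.3). This semigroup contracts both the Hilbert–Schmidt norm and the trace norm of Hermitian matrices. Furthermore,

$$
\|\Pi Z^{\rm d}\|\le w^{-d/2}\|Z\|_1,\qquad\|\Xi P_zK+KP_z\Xi\|_1\le2|Ke_z| .
$$

The Itô isometry yields $\mathbb E\|\Pi K_s^{\rm d}\|^2\le\|K_0\|^2+4w^{-d}\tau\mathfrak m$. Integrating (8.4), we find

$$
\mathfrak m\le(1+4\tau)\|K_0\|^2+C\eta\tau^2\mathfrak m.
$$

The last term is at most $\mathfrak m/2$ if $c_0$ is small. ∎

**Corollary 8.3.** *For a smooth real function $\Phi$ and $s\in I$,*

$$
\mathbb E'\big(\Phi(G_s)-\mathbb E'\Phi(G_s)\big)^2\le10\tau^2\,\mathbb E'\|\nabla\Phi(G_s)\|^2 .
$$

*Proof.* Let $\Phi_{s'}(G)=\mathbb E[\Phi(G_s)\mid G_{s'}=G]$. By Itô's formula, the left hand side equals

$$
\int_{t-\tau}^s\mathbb E'\sum_z\big(d\Phi_{s'}(G_{s'})[D_z]\big)^2ds'.
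$$

If $g$ is a real function with $\|g\|=1$, then $\sum_zg_zD_z=2\mathcal K(G,g)$ is a tangent vector of norm at most $1$. By Lemma 8.2 and the Cauchy–Schwarz inequality,

$$
\Big(\sum_zg_z\,d\Phi_{s'}(G_{s'})[D_z]\Big)^2\le10\tau\,\mathbb E\big[\|\nabla\Phi(G_s)\|^2\,\big|\,G_{s'}\big].
$$

Take the supremum over $g$ and integrate in $s'$. ∎

### 8.3 Proof of Proposition 4.3

**(a)** By (8.2), Lemma 8.1 applies to $G$ with $\mathfrak m=V$. This controls $(1-\Pi)G^{\rm d}$.

For the low frequencies, the function $\mathbb EG_s^{\rm d}$ is $2$-periodic with mean $\nu$. As $w$ is even, $\mathbb E\operatorname{Tr}\pi_xG_s=\nu$. Let $F$ solve $\partial F+i[h,F]-F^{\rm o}=0$ on $[0,s]$, with $F_s=\pi_x$. Then $\operatorname{Tr}FG$ is a martingale. By (7.1), (7.2) and (2.4),

$$
\mathbb E(\operatorname{Tr}\pi_xG_s-\nu)^2=4\int_0^s\mathbb E\|\mathcal K(G,F)^{\rm d}\|^2\le\tfrac12\|F_0\|^2+\int_0^s\|F^{\rm o}\|^2=\tfrac12\|\pi_x\|^2 .
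$$

The last equality is the energy balance for $F$. Since $\|\pi_x\|^2=w^{-d}\le\eta$, summation over $x$ and integration over $I$ prove (a).

**(b)** Let $\tilde F=\mathcal U_\sigma F_s$ and $\Delta=G_{s+\sigma}-\mathcal U_\sigma G_s$. By hypothesis $\|F_{s+\sigma}-\tilde F\|\le3\sigma\sqrt V$. Hence

$$
\|\mathcal K_{s+\sigma}-\mathcal U_\sigma\mathcal K_s\|\le3\sigma\sqrt V+2\|\Delta\tilde F\|.
$$

The matrix $\tilde F$ is deterministic under $\mathbb E'$, so (8.2) gives $\mathbb E'\|\Delta\tilde F\|^2\le4\sigma V$. Lemma 8.1, applied under $\mathbb E'$, bounds the contribution of $(1-\Pi)\mathcal K^{\rm d}$ by $C\eta\tau V$.

For $\Pi\mathcal K^{\rm d}$, apply Corollary 8.3 to the functions

$$\Phi^x(G)=\operatorname{Re}\operatorname{Tr}\pi_xGF_s(1-G).$$

Their gradients satisfy $\|\nabla\Phi^x\|\le\|F_s(1-G)\pi_x\|+\|\pi_xGF_s\|$, so that

$$\sum_x\|\nabla\Phi^x\|^2\le4w^{-d}V.$$

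Therefore $\mathbb E'\|\Pi(\mathcal K_s^{\rm d}-\mathbb E'\mathcal K_s^{\rm d})\|^2\le40\eta\tau^2V$. Integration over $I$ proves (b). ∎

## Appendix A. Proof of (8.1)

The normalized Fourier coefficient of $(\mathcal U_\sigma K)^{\rm d}$ at momentum $p$ is the Hilbert–Schmidt product of $K$ with the unit vector

$$
E_{p,\sigma}=V^{-1/2}\,\mathcal U_{-\sigma}(e^{ip\cdot x}).
$$

For different $p$, these vectors lie in mutually orthogonal eigenspaces of conjugation by translations. Let $K_p$ be the component of $K$ in the eigenspace labelled by $p$.

The symbol of $h$ is $(J/d)\sum_i\cos p_i$. Hence $\langle E_{p,\sigma},E_{p,\sigma'}\rangle$ is a product of $d$ Riemann sums, each of modulus at most $1$. The $i$-th sum equals $\mathrm J_0(z_i)+O(|z_i|/L)$, where $\mathrm J_0$ is the Bessel function and

$$z_i=2(J/d)(\sigma-\sigma')\sin(p_i/2).$$

Choose $i$ with $|p_i|$ maximal. Since $|\mathrm J_0(z)|\le|z|^{-1/2}$ and $L\ge J$, for $\sigma,\sigma'\in[0,\sigma_0]$ we have

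$$
|\langle E_{p,\sigma},E_{p,\sigma'}\rangle|\lesssim(J|p||\sigma-\sigma'|)^{-1/2}+\sigma_0 .
$$

Schur's test gives, for $p\ne0$,

$$
\int_0^{\sigma_0}|\langle E_{p,\sigma},K\rangle|^2d\sigma\lesssim\sigma_0\big((J\sigma_0|p|)^{-1/2}+\sigma_0\big)\|K_p\|^2 .
$$

The Fourier multiplier of $1-\Pi$ vanishes at $p=0$, and its squared modulus is $\lesssim\min\{1,(w|p|)^{1/2}\}$. Summing over $p$ bounds the left hand side of (8.1) by

$$C\sigma_0\big((w/(J\sigma_0))^{1/2}+\sigma_0\big)\|K\|^2\lesssim\eta\,\sigma_0\|K\|^2. \qquad ∎$$

## Appendix B. Proof of (5.3)

We have $|\hat1_A(q)|^2=\prod_i\sin^2(\ell q_i/2)/\sin^2(q_i/2)$. Restrict the sum to

$$
\frac{C_1}{JT}\le q_1\le\frac{c_1}J,\qquad|q_i|\le\frac\pi\ell\quad(i\ge2).
$$

Recall that $\ell\ge JT$. For suitable constants $C_1\ge4\pi$ and $c_1>0$, on this set $k(q)\approx Jq_1$ and $1/T\le k(q)\le1$.

Each transverse coordinate takes at least $L/(2\ell)$ values, and for each of them the corresponding factor is at least $4\ell^2/\pi^2$. Thus the sum in (5.3) is at least a constant times

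$$
J\ell^{d-1}\cdot\frac1L\sum_{q_1}\frac{\sin^2(\ell q_1/2)}{q_1}.
$$

Group the values of $q_1$ into blocks of $m=\lceil L/\ell\rceil$ consecutive points. On a complete block,

$$
\sum\sin^2(\ell q_1/2)\ge\frac m2-\frac1{2\sin(\pi\ell/L)}\ge\frac m4 ,
$$

because $\ell\le L/2$. Within a block, $q_1$ varies by a factor of at most $2$. Comparison with $\int dq_1/q_1$ gives the lower bound $c(\log T-C)$ for the normalized sum over $q_1$. This proves (5.3) when $T_0$ is large. ∎
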